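\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\serv}{\mathsf{serv}}
\newcommand{\move}{\mathsf{move}}
\newcommand{\opt}{\mathsf{cost}^*}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\argmin}{argmin}

\title{Multiscale perturbations for MTS:\\ volume growth and direct sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace*{-0.5in}

\begin{abstract}
We give an algorithm for metrical task systems (MTS) whose competitive ratio on an $n$-point metric space is $O(\Lambda)$, where $\Lambda\le(\log n)^2$ is an explicit functional of the volume growth of balls. For aspect ratio $\Delta\ge2$, this is $O(\log n\log\Delta)$. The bound is additive over the factors of an $\ell_1$ product. Thus a product of $k$ spaces with $n$ points each has ratio $O(k(\log n)^2)$, where earlier results give $O(k^2(\log n)^2)$. The service cost never exceeds the offline optimum, and no additive constants are needed. This strengthens the $O((\log n)^2)$ theorem of Ebrahimnejad and Lee (2021). We also prove matching lower bounds in terms of the sizes and aspect ratios of the factors. The algorithm adds one random Lipschitz function to the work function and follows the minimizer.
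\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}
\newpage

\section{Introduction}

Fix a metric space $(X,d)$ with $n\ge2$ points and a starting state $\rho_0\in X$. In a metrical task system \cite{BLS92}, cost functions $c_1,\ldots,c_T:X\to[0,\infty]$, none identically infinite, arrive one at a time. After seeing $c_t$, an online algorithm selects a state $\rho_t$. It pays the \emph{service} and \emph{movement} costs
\[
\serv:=\sum_{t=1}^T c_t(\rho_t),\qquad \move:=\sum_{t=1}^T d(\rho_{t-1},\rho_t).
\]
Write $\opt$ for the least value of $\serv+\move$ over all sequences of states. The cost functions are fixed before the algorithm draws its random bits. The algorithm is \emph{$\alpha$-competitive} if $\E[\serv+\move]\le\alpha\cdot\opt+\beta$, for some $\beta$ that does not depend on the cost functions. The same terminology applies to each of the two costs separately.

Bubeck, Cohen, Lee, and Lee \cite{BCLL19} obtained the ratio $O(\log n)$ on ultrametrics, and hence $O((\log n)^2)$ on all spaces by random embeddings \cite{FRT04}. Coester and Lee \cite{CL19} achieved the same ratios while being $1$-competitive for service costs. Ebrahimnejad and Lee \cite{EL21} proved the latter theorem for general spaces using a regularizer built directly from the metric. Bubeck, Coester, and Rabani \cite{BCR23} then showed that every space has ratio $\Omega(\log n)$, and that some spaces have ratio $\Omega((\log n)^2)$. A better upper bound must therefore use more about $X$ than its cardinality.

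One such bound involves the \emph{aspect ratio} $\Delta$, which is the diameter divided by the least nonzero distance. The multi-embeddings of Bartal and Mendel \cite{BM04}, combined with \cite{BCLL19}, give the ratio $O(\log n\log\Delta\log\log\Delta)$.

\paragraph{Volume growth and products.}
Throughout, $\log$ denotes the base-$2$ logarithm and $B(x,r)$ denotes a closed ball. As $r$ grows, the volume of $B(x,r)$ doubles $\lfloor\log n\rfloor$ times. We count the doublings at each scale and define
\[
h_j(x):=\bigl\lfloor\log|B(x,2^{j+1})|\bigr\rfloor-\bigl\lfloor\log|B(x,2^{j})|\bigr\rfloor,
\qquad
\Lambda(X):=\max_{x\in X}\Bigl(\sum_{j\in\mathbb Z}\sqrt{h_j(x)}\Bigr)^2 .
\]
The $h_j(x)$ are nonnegative integers with sum $\lfloor\log n\rfloor$, and at most $2+\log\Delta$ of them are nonzero. By Cauchy--Schwarz,
\begin{equation}\label{eq:range}
\lfloor\log n\rfloor\le\Lambda(X)\le\log n\cdot\min\{\log n,\ 2+\log\Delta\}.
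\end{equation}

\begin{theorem}\label{thm:main}
Every finite metric space $X$ admits a randomized online algorithm such that, for all cost sequences,
\[
\serv\le\opt\quad\text{with probability one},\qquad\text{and}\qquad \E[\move]\le O(\Lambda(X))\cdot\opt .
\]
\end{theorem}

By \eqref{eq:range}, this contains the guarantee of \cite{CL19,EL21} for general spaces, whose service bound holds in expectation and up to an additive constant. It also removes the factor $\log\log\Delta$ from the aspect ratio bound. When one scale dominates the sum, it gives the optimal ratio $O(\log n)$. Bounded-degree expanders are an example, since there $h_j(x)\le O(2^j)$ and the diameter is $O(\log n)$. (For expanders, \cite{BM04} gives a special multi-embedding into a tree with constant distortion.)

The \emph{$\ell_1$ product} of spaces $(X_1,d_1),\ldots,(X_k,d_k)$ is the set $X_1\times\cdots\times X_k$ with the metric $\sum_i d_i(x_i,y_i)$. The cost functions on a product are arbitrary, so the problem does not separate into one problem per factor. The competitive ratios add nonetheless.

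\begin{theorem}\label{thm:product}
If $X$ is a subspace of the $\ell_1$ product of $X_1,\ldots,X_k$, then Theorem~\ref{thm:main} holds with $\sum_i\Lambda(X_i)$ in place of $\Lambda(X)$. For each factor $X_i$ that is an ultrametric, the term $\Lambda(X_i)$ can be replaced by $\log|X_i|$.
\end{theorem}

For $k$ factors with $n$ points each, the ratio is $O(k(\log n)^2)$. The earlier bounds give only $O(k^2(\log n)^2)$, as the aspect ratio is unrestricted. This case includes the weighted and generalized $k$-server problems \cite{KT04} on $n$-point spaces. (For those problems on uniform metrics, Hwang \cite{Hwa26} gives bounds that are independent of $n$.) Together with the universal lower bound of \cite{BCR23}, Theorem~\ref{thm:product} also shows that every $\ell_1$ product $X$ of ultrametrics has ratio $\Theta(\log|X|)$.

Both theorems are sharp throughout the range of their parameters.

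\begin{theorem}\label{thm:lower}
There is a constant $\Delta_0$ such that the following holds for every $k\ge1$ and all $n_i\ge\Delta_i\ge\Delta_0$, $i=1,\ldots,k$. There are metric spaces $X_i$, with at most $n_i$ points and aspect ratio at most $\Delta_i$, such that every randomized algorithm on their $\ell_1$ product has competitive ratio
\[
\Omega\Bigl(\sum_{i=1}^k\log n_i\log\Delta_i\Bigr).
\]
\end{theorem}

In particular, for $2\le\Delta\le n$, the worst competitive ratio among spaces with at most $n$ points and aspect ratio at most $\Delta$ is $\Theta(\log n\log\Delta)$. The lower bound of \cite{BCR23} is the case $k=1$, $\Delta_1=n_1$. Our proof uses their recursive diamonds, with many parallel branches in place of two.

These results do not determine the optimal ratio of each individual space. For instance, a complete binary ultrametric has $\Lambda=\Theta((\log n)^2)$ and ratio $\Theta(\log n)$, which is why Theorem~\ref{thm:product} treats ultrametrics separately.

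\paragraph{Competitive analysis via perturbations.}
The algorithms of \cite{CL19,EL21} run mirror descent on a polytope of flows. We instead follow a perturbed leader, in the sense of Hannan \cite{Han57} and Kalai and Vempala \cite{KV05}. The algorithm draws a random Lipschitz function $G$ once, and always occupies the minimizer of a work function plus $G$. The Lipschitz property alone controls the service cost. The movement cost is small if the minimizer responds slowly to increases in the work function. This second property passes to products: after we condition on the noise in all other coordinates, a single coordinate faces a problem of the same kind.

The construction of $G$ borrows several ideas. Choosing centers by volume, weighting them by volume ratios, and separating heavy centers from light ones follow \cite{EL21}. Tuning each noise scale to the logarithm of a volume ratio follows the learning rates of \cite{CL19}, and Lemma~\ref{lem:exit} parallels their treatment of the shift in the entropy. Exponential bonuses on cluster centers appear in \cite{MPX13}, and the use of memorylessness to bound leader changes comes from \cite{KV05}.

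\section{Stable perturbations}

\begin{definition}\label{def:stable}
A random function $G:X\to\R$ is \emph{$C$-stable} if the following two conditions hold.
\begin{enumerate}
\item[(i)] $G$ is always $1$-Lipschitz.
\item[(ii)] Let $Y\subseteq X$ be nonempty, and let $w_0\le w_1\le\cdots\le w_T$ be fixed real functions on $Y$. Then almost surely each $w_t+G$ has a unique minimizer $x_t$ on $Y$, and with $m_t:=\min_Y(w_t+G)$,
\[
\E\sum_{t=1}^T d(x_{t-1},x_t)\le C\bigl(\E[m_T-m_0]+\diam Y\bigr).
\]
\end{enumerate}
\end{definition}

The restriction of a $C$-stable function to a subspace is again $C$-stable.

\subsection{The perturbed dynamics}

We use a work function that weights service by $3$ and movement by $2$:
\begin{equation}\label{eq:work}
W_0(x):=2d(\rho_0,x),\qquad W_t(x):=\min_{y\in X}\bigl\{W_{t-1}(y)+3c_t(y)+2d(y,x)\bigr\}.
\end{equation}
The algorithm samples $G$ in advance, and at time $t$ plays
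\begin{equation}\label{eq:alg}
\rho_t\in\argmin_{x\in X}\{W_t(x)+G(x)\}.
\end{equation}

This can also be read as regularization of the work function, as in \cite{ABBS10}, through the usual correspondence between perturbations and regularizers \cite{ALST14}. Let $\Phi(\mu)$ be the infimum of $\E\,G(U)$ over all couplings of $G$ with a random point $U$ of law $\mu$. Then $\Phi$ is convex, and the law of $\rho_t$ minimizes $\langle\mu,W_t\rangle+\Phi(\mu)$. The regularizer is thus defined on the probability simplex of $X$ itself.

\subsection{Products}

\begin{lemma}\label{lem:product}
Suppose $G_1,\ldots,G_k$ are independent and $G_i$ is $C_i$-stable on $X_i$. Then $G(x):=\sum_iG_i(x_i)$ is $(\sum_iC_i)$-stable on the $\ell_1$ product.
\end{lemma}

\begin{proof}
Condition (i) is immediate. For (ii), fix $i$, let $Y_i$ be the projection of $Y$ to $X_i$, and condition on all $G_j$ with $j\ne i$. The functions
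\[
w^i_t(z):=\min\Bigl\{w_t(x)+\sum_{j\ne i}G_j(x_j)\ :\ x\in Y,\ x_i=z\Bigr\},\qquad z\in Y_i,
\]
are nondecreasing in $t$ and do not depend on $G_i$. We have $\min_{Y_i}(w^i_t+G_i)=m_t$, and the $i$th coordinate of any minimizer of $w_t+G$ minimizes $w_t^i+G_i$. That coordinate is therefore almost surely unique. Since $\diam Y_i\le\diam Y$, its expected movement is at most $C_i(\E[m_T-m_0]+\diam Y)$. Now sum over $i$.
\end{proof}

Theorems~\ref{thm:main} and~\ref{thm:product} follow by combining Lemma~\ref{lem:product} with the two statements below. We prove the first in Section~\ref{sec:service} and the second in Section~\ref{sec:lipschitz}.

\begin{theorem}\label{thm:alg}
If $G$ is $C$-stable, then the algorithm \eqref{eq:alg} always satisfies $\serv\le\opt$, and it satisfies $\E[\move]\le9C\cdot\opt$.
\end{theorem}

\begin{theorem}\label{thm:exists}
Every finite metric space $X$ carries an $O(\Lambda(X))$-stable function. Every $n$-point ultrametric carries an $O(\log n)$-stable function.
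\end{theorem}

\section{Construction of a stable perturbation over $(X,d)$}

At each scale we partition $X$ into cells, give independent bonuses to the cells of small relative volume, and let each bonus decay linearly outside its cell. The slopes of this decay are parameters, which we choose in Section~\ref{sec:lipschitz}.

\subsection{Hierarchical cells}

Multiply $d$ by a power of $2$ so that distinct points are at distance more than $5$. This affects neither $\Lambda(X)$ nor the existence of a $C$-stable function. For each integer $\ell\ge0$, put $r_\ell:=4^\ell$.

Scan the points $x\in X$ in order of nonincreasing $|B(x,2r_\ell)|$. Declare $x$ a \emph{center of level $\ell$} if $B(x,2r_\ell)$ is disjoint from the balls of the same radius around the earlier centers of that level. Centers of different levels are regarded as different objects. Assign each $y\in X$ to the first center $u$ of level $\ell$ for which $B(u,2r_\ell)$ meets $B(y,2r_\ell)$. Such a center exists and is scanned no later than $y$, so
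\[
d(y,u)\le4r_\ell\qquad\text{and}\qquad|B(u,2r_\ell)|\ge|B(y,2r_\ell)|.
\]
Let $P_u$ be the set of points assigned to $u$; it contains $u$.

Say that $u$ is \emph{available at $x$} if $d(x,P_u)\le r_\ell$. In this case,
\begin{equation}\label{eq:avail}
d(x,u)\le5r_\ell\qquad\text{and}\qquad|B(u,2r_\ell)|\ge|B(x,r_\ell)|.
\end{equation}
At level $0$, the only center available at $x$ is $x$ itself. For a center $u$ of level $\ell$, define
\[
\theta_u:=\frac{|B(u,2r_\ell)|}{|B(u,52r_\ell)|},\qquad z_u:=\log(1/\theta_u).
\]
Call $u$ \emph{light} if $\theta_u\le1/2$, that is, if $z_u\ge1$. Otherwise call it \emph{heavy}.

\begin{lemma}\label{lem:siblings}
If $F$ is a set of centers of level $\ell$ with pairwise distances at most $50r_\ell$, then $\sum_{u\in F}\theta_u\le1$. In particular, $F$ contains at most one heavy center.
\end{lemma}

\begin{proof}
The balls $B(v,2r_\ell)$, $v\in F$, are disjoint, and their union lies in $B(u,52r_\ell)$ for each $u\in F$.
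\end{proof}

Write $\varphi(z):=\min\{z,\sqrt z\}$. This function is increasing and concave with $\varphi(0)=0$, and so it is subadditive.

\begin{lemma}\label{lem:telescope}
Let $x\in X$, and for each $\ell\ge0$ let $u_\ell$ be a center of level $\ell$ available at $x$. Then
\[
\sum_\ell z_{u_\ell}\le3\log n\qquad\text{and}\qquad\sum_\ell\varphi(z_{u_\ell})\le12\sqrt{\Lambda(X)}.
\]
\end{lemma}

\begin{proof}
Put $g_j:=\log\bigl(|B(x,2^{j+1})|/|B(x,2^j)|\bigr)$. By \eqref{eq:avail},
\[
z_{u_\ell}\le\log\frac{|B(x,64r_\ell)|}{|B(x,r_\ell)|}=g_{2\ell}+\cdots+g_{2\ell+5}.
\]
Each index $j$ occurs for at most three values of $\ell$. This proves the first bound, and shows that $\sum_\ell\varphi(z_{u_\ell})\le3\sum_j\varphi(g_j)$.

Let $J\ge1$ be the number of indices with $h_j(x)\ge1$. For these indices, $g_j\le h_j(x)+1\le2h_j(x)$. The other indices form at most $J+1$ intervals. On each such interval $\lfloor\log|B(x,2^j)|\rfloor$ does not change, so the $g_j$ sum to at most $1$. Hence
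\[
\sum_j\varphi(g_j)\le\sqrt2\sum_j\sqrt{h_j(x)}+J+1\le4\sum_j\sqrt{h_j(x)}.\qedhere
\]
\end{proof}

\subsection{The noise}

Suppose each center $u$ has been given a \emph{slope} $s_u\ge s_*$, where $s_*>0$. For a light center $u$ of level $\ell$, set
\[
\eta_u:=6z_u,\qquad\sigma_u:=s_ur_\ell/\eta_u .
\]
Let $\xi_u$ be a standard exponential variable conditioned to lie in $[0,\eta_u]$, drawn independently for each light center. The \emph{bonus} of $u$ is $N_u:=\sigma_u\xi_u\in[0,s_ur_\ell]$. Heavy centers have bonus $N_u:=0$. Define
\begin{equation}\label{eq:G}
G_\ell(x):=\min\bigl\{s_u\,d(x,P_u)-N_u\ :\ u\text{ of level }\ell\text{ available at }x\bigr\},\qquad G:=\sum_{\ell\ge0}G_\ell .
\end{equation}
If all centers of level $\ell$ are heavy, then $G_\ell=0$. A light center requires some pairwise distance to lie in $(2r_\ell,52r_\ell]$, so only $O(n^2)$ levels contribute.

The movement of the minimizer is governed by the quantity
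\begin{equation}\label{eq:H}
H:=\max\ \sum_{\ell\ge0}\Bigl(\one\{u_\ell\text{ is light}\}\,\frac{z_{u_\ell}}{s_{u_\ell}}+\frac{\min\{1,z_{u_\ell}\}}{s_*}\Bigr),
\end{equation}
where the maximum is over all $x$ and $(u_\ell)$ as in Lemma~\ref{lem:telescope}. We prove the following in Section~\ref{sec:movement}.

\begin{proposition}\label{prop:stable}
For every choice of slopes, $G$ satisfies condition (ii) of Definition~\ref{def:stable} with $C=O(1+H)$.
\end{proposition}

\subsection{Lipschitz analysis}\label{sec:lipschitz}

Larger slopes reduce $H$ but increase the Lipschitz constant of $G$. The square roots in $\Lambda$ come from balancing these two effects.

\begin{lemma}\label{lem:lip}
If $u_\ell$ attains the minimum defining $G_\ell(x)$ for each $\ell$, then for every $y\in X$,
\[
G(y)-G(x)\le d(x,y)\sum_{\ell\,:\,u_\ell\text{ light}}s_{u_\ell}.
\]
\end{lemma}

\begin{proof}
The center whose cell contains $y$ shows that $G_\ell(y)\le0$. If $u_\ell$ is heavy, then $G_\ell(x)\ge0\ge G_\ell(y)$.

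For the light case, note that $G_\ell(y)\le s_u\,d(y,P_u)-N_u$ holds for every center $u$ of level $\ell$, because the right side is positive when $u$ is not available at $y$. Taking $u=u_\ell$ gives $G_\ell(y)-G_\ell(x)\le s_{u_\ell}d(x,y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exists}]
Put $S:=12\sqrt{\Lambda(X)}$ and choose
\[
s_u:=\max\{1,\sqrt{z_u}\}/S,\qquad s_*:=1/S.
\]
A light center has $s_u=\varphi(z_u)/S$, so $G$ is $1$-Lipschitz by Lemmas~\ref{lem:lip} and~\ref{lem:telescope}. The $\ell$th term of \eqref{eq:H} is at most $2S\varphi(z_{u_\ell})$, so $H\le2S^2$. Proposition~\ref{prop:stable} now shows that $G$ is $O(\Lambda(X))$-stable.

If $X$ is an ultrametric, choose instead $s_u=s_*=1$. Then $H\le6\log n$ by Lemma~\ref{lem:telescope}. The cells of level $\ell$ are exactly the balls of radius $2r_\ell$, and distinct cells are at distance more than $2r_\ell$. So $G_\ell$ is constant on each cell, with values in $[-r_\ell,0]$. Therefore
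\[
|G(x)-G(y)|\le\sum_{\ell\,:\,2r_\ell<d(x,y)}r_\ell\le d(x,y),
\]
and Proposition~\ref{prop:stable} applies again.
\end{proof}

\section{Algorithm and competitive analysis}

\subsection{Bounding the service cost}\label{sec:service}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Each $W_t$ is finite and $2$-Lipschitz, so \eqref{eq:work} implies $W_t\ge W_{t-1}$. Put $m_t:=\min_X(W_t+G)$. Since $G$ is $1$-Lipschitz,
\begin{equation}\label{eq:cone}
W_t(x)+G(x)\ge W_0(x)+G(x)\ge G(\rho_0)+d(\rho_0,x).
\end{equation}
In particular, $m_0=G(\rho_0)$, and $\rho_0$ is the unique minimizer at time $0$.

Let $y$ attain the minimum in the definition of $W_t(\rho_t)$. Then
\[
W_t(y)\le W_{t-1}(y)+3c_t(y)=W_t(\rho_t)-2d(y,\rho_t).
\]
It follows that $W_t(y)+G(y)\le m_t-d(y,\rho_t)$, which forces $y=\rho_t$. Consequently
\[
m_t=W_{t-1}(\rho_t)+3c_t(\rho_t)+G(\rho_t)\ge m_{t-1}+3c_t(\rho_t),
\]
and so $3\cdot\serv\le m_T-m_0$.

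Consider an optimal offline solution, with service cost $S^*$, movement cost $M^*$, and final state $x^*$. By \eqref{eq:work}, $W_T(x^*)\le3S^*+2M^*$. Also $G(x^*)-G(\rho_0)\le M^*$. Hence
\begin{equation}\label{eq:total}
m_T-m_0\le3\cdot\opt,
\end{equation}
which proves the service bound.

By \eqref{eq:cone} and \eqref{eq:total}, all minimizers up to time $T$ lie in the deterministic set $Y:=B(\rho_0,3\cdot\opt)$. Apply condition (ii) to the restrictions of $W_0,\ldots,W_T$ to $Y$. This gives $\E[\move]\le C(3+6)\cdot\opt$.
\end{proof}

\subsection{Bounding the movement cost}\label{sec:movement}

We now prove Proposition~\ref{prop:stable}. Fix $Y$ with $|Y|\ge2$ and functions $w_0\le\cdots\le w_T$ on $Y$. Let $L$ be the least integer with $r_L\ge\diam Y$, so that $r_L\le4\diam Y$. Condition on the bonuses of the levels above $L$, and add $\sum_{\ell>L}G_\ell$ to every $w_t$. We may then assume that $G=G_0+\cdots+G_L$.

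\paragraph{Addresses.}
An \emph{address} is a tuple $(u_0,\ldots,u_L,u_{L+1})$ in which $u_0\in Y$, each $u_\ell$ with $\ell\le L$ is a center of level $\ell$ available at $u_0$, and $u_{L+1}$ is a dummy center shared by all addresses. A center $u$ of level $\ell$ is a \emph{child} of a center $p$ of level $\ell+1$ if some address contains both. A center may be a child of several centers.

For $\ell<L$, \eqref{eq:avail} shows that each child of $p$ is within $25r_\ell$ of $p$. Two children of the dummy center are within $10r_L+\diam Y\le11r_L$ of each other. So Lemma~\ref{lem:siblings} applies to the children of any center.

Two distinct addresses \emph{split at level $\ell$} if $\ell$ is the largest index at which they differ. Their centers of level $\ell$ are then distinct children of one center, so at least one of the two is light. Their points $u_0$ are at distance at most $40r_\ell$: use \eqref{eq:avail} at level $\ell+1$ if $\ell<L$, and $\diam Y\le r_L$ if $\ell=L$.

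At step $t$, give each address the \emph{score}
\[
w_t(u_0)+\sum_{\ell=0}^L\bigl(s_{u_\ell}d(u_0,P_{u_\ell})-N_{u_\ell}\bigr).
\]
By \eqref{eq:G}, the least score is $m_t$, and the minimizers of $w_t+G$ are the points of the addresses with least score. The difference of the scores of two distinct addresses involves the bonus of a light center, so it has a continuous distribution. Almost surely there are no ties, which proves the uniqueness in (ii).

\paragraph{Continuous time.}
Pass from the scores at one step to those at the next by raising the addresses one at a time, in a fixed order and at unit speed. From now on $t$ denotes this continuous time. Let $m(t)$ be the least score, and call the address attaining it the \emph{leader}. While one address is being raised, the leader can change at most once, from that address to the best of the others.

If the old and new leaders split at level $\ell$, we say that the change has \emph{level} $\ell$ and \emph{weight} $r_\ell$. The change is \emph{light} if the level-$\ell$ center of the old leader is light. Let $M$ be the total weight of all changes and $A$ the total weight of the light ones. Both are bounded random variables. By the triangle inequality, the total movement of the minimizer is at most $40M$.

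\begin{lemma}\label{lem:updown}
It holds that $M\le3A+2r_L$.
\end{lemma}

\begin{proof}
Consider the sum of $r_\ell$ over the levels $\ell\le L$ at which the leader's center is light. This sum lies in $[0,\frac43r_L]$. A light change of level $\ell$ decreases it by at most $\frac43r_\ell$. Any other change of level $\ell$ replaces a heavy center by a light one at that level, and so increases the sum by at least $r_\ell-\sum_{j<\ell}r_j\ge\frac23r_\ell$. Thus $\frac23(M-A)-\frac43A\le\frac43r_L$.
\end{proof}

For a center $u$, define
\[
D_u:=\int\one\{\text{the leader contains }u\}\,dm(t),
\]
and let $v_u$ be the number of maximal time intervals during which the leader contains $u$. For a light center $u$ of level $\ell$, let $e_u$ count the changes of level $\ell$ whose old leader contains $u$.

\begin{lemma}\label{lem:exit}
For every light center $u$ of level $\ell\le L$,
\[
r_\ell\,\E e_u\le\frac{6z_u}{s_u}\,\E D_u+\frac{\theta_u}{8}\sum_{p\,:\,u\text{ is a child of }p}\Bigl(\frac{\E D_p}{s_*}+r_\ell\,\E v_p\Bigr).
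\]
\end{lemma}

\begin{proof}
We may assume that some but not all addresses contain $u$, since otherwise $e_u=0$. Condition on all bonuses except $N_u$, and abbreviate $\xi=\xi_u$, $\eta=\eta_u$, $\sigma=\sigma_u$.

Let $a(t)$ be the least score among addresses containing $u$, computed without the term $-N_u$. Let $b(t)$ be the least score among the other addresses. Neither depends on $\xi$, and
\[
m(t)=\min\{a(t)-\sigma\xi,\ b(t)\}.
\]
Put $\tau(t):=(a(t)-b(t))/\sigma$. Let $I$ be the set of times $t$ at which the address being raised contains $u$, attains $a(t)$, and agrees above level $\ell$ with the address attaining $b(t)$. The set $I$ does not depend on $\xi$. It meets the period during which a given address is raised in an initial subinterval, on which $a'=1$ and $b'=0$.

A change counted by $e_u$ can happen only in such a subinterval, at a time when $\tau(t)=\xi$. Since $\tau'=1/\sigma$ there,
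\begin{equation}\label{eq:crossing}
\E e_u\le\frac1\sigma\int_I g(\tau(t))\,dt,
\end{equation}
where $g$ is the density of $\xi$. This density vanishes outside $[0,\eta]$, and on that interval
\[
g(\tau)=\frac{e^{-\tau}}{1-e^{-\eta}}=\Pr[\xi>\tau]+\frac1{e^\eta-1}.
\]
We estimate the contributions of these two terms to \eqref{eq:crossing} separately.

If $t\in I$ and $\xi>\tau(t)$, then the address being raised is the leader, and $m'(t)=1$. Hence
\begin{equation}\label{eq:first}
\int_I\Pr[\xi>\tau(t)]\,dt\le\E D_u .
\end{equation}

For the second term, let $I':=\{t\in I:0\le\tau(t)\le\eta\}$, and fix any value of $\xi$. Define
\[
\psi(t):=\min\{a(t),\ m(t)+\sigma\eta\}.
\]
This function is nondecreasing, and $m\le\psi\le m+\sigma\eta$. On $I'$ we have $m\ge a-\sigma\eta$, so $\psi=a$ and $\psi'=1$ almost everywhere there.

At a time in $I'$, the leader is one of the two addresses attaining $a$ and $b$. These two have the same center $p$ of level $\ell+1$, and $u$ is a child of $p$. On each maximal interval during which the leader contains $p$, the increase of $\psi$ exceeds that of $m$ by at most $\sigma\eta=s_ur_\ell$. Therefore, for every value of $\xi$, the length of $I'$ satisfies
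\begin{equation}\label{eq:second}
|I'|\le\sum_{p\,:\,u\text{ is a child of }p}(D_p+s_ur_\ell\,v_p).
\end{equation}

Finally, $r_\ell/\sigma=\eta/s_u$, and since $\theta_u\le1/2$,
\[
\frac{\eta}{e^\eta-1}\le e^{-\eta/2}=e^{-3z_u}\le\theta_u^4\le\frac{\theta_u}8 .
\]
Multiply \eqref{eq:crossing} by $r_\ell$, insert \eqref{eq:first} and \eqref{eq:second}, and remove the conditioning.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stable}]
We sum Lemma~\ref{lem:exit} over all light centers $u$. The left sides add up to $\E A$.

Let $\Theta_p\le1$ be the sum of $\theta_u$ over the light children $u$ of $p$. If $u'$ is any child of $p$, then $\Theta_p\le\min\{1,z_{u'}\}$. This is clear when $u'$ is light. When $u'$ is heavy, Lemma~\ref{lem:siblings} gives $\Theta_p\le1-\theta_{u'}\le z_{u'}$. Writing $(u_\ell)$ for the leader at time $t$, the terms involving $D_u$ and $D_p$ thus add up to at most
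\[
\E\int\sum_{\ell=0}^L\Bigl(\one\{u_\ell\text{ is light}\}\frac{6z_{u_\ell}}{s_{u_\ell}}+\frac{\min\{1,z_{u_\ell}\}}{8s_*}\Bigr)\,dm(t)\le6H\,\E[m_T-m_0].
\]

In the remaining terms, each interval counted by $v_p$, with $p$ of level $\ell+1$, is charged at most $r_\ell/8$. The intervals present at the start are charged at most $r_L/6$ in total. A change of level $j$ starts new intervals only for centers of level at most $j$, and these are charged at most $r_j/24$ in total. We conclude that
\[
\E A\le6H\,\E[m_T-m_0]+\frac{\E M}{24}+\frac{r_L}6 .
\]
Combining this with Lemma~\ref{lem:updown} and rearranging gives $\E M\le21H\,\E[m_T-m_0]+3r_L$. The movement is at most $40M$ and $r_L\le4\diam Y$, so the proposition follows.
\end{proof}

\section{Lower bounds}

The recursion in this section follows the plan of \cite{BCR23}. Parallel branches advance at random, in pieces too cheap to justify switching branches, and only the slowest branch is continued. With $2^{\Theta(h)}$ branches, the slowest one lags by about $\sqrt h$ standard deviations.

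\subsection{Request sequences}

A \emph{request sequence from $s$ to $t$} in a finite metric space $Y$ is a random sequence of nonempty sets $R_1,\ldots,R_\tau\subseteq Y$ with $R_\tau=\{t\}$. Its length is bounded, and we make it deterministic by repeating the last request. A strategy starts at $s$ and, on seeing $R_i$, must move to a point of $R_i$. Call the sequence a \emph{$(V,W)$-sequence} if every online strategy moves at least $V$ in expectation, while every realization can be served offline with movement at most $W$. It is \emph{cyclic} if $s=t$.

A request $R$ corresponds to the cost function that is $0$ on $R$ and $\infty$ elsewhere. (The finite value $2\diam Y$ works equally well, as it pays for a round trip to $R$.) Repeating a cyclic $(V,W)$-sequence independently and applying Yao's principle shows that the competitive ratio on $Y$ is at least $V/W$.

Fix an integer $m\ge2$. Let $H_0$ be a unit edge whose endpoints are the \emph{terminals} $s$ and $t$. To form $H_{j+1}$, join two new terminals $s,t$ by $m$ parallel \emph{branches}, each consisting of seven copies of $H_j$ in series. We use the shortest-path metric. The terminals of $H_j$ are at distance $7^j$ and every vertex lies on a shortest path between them, so $H_j$ has diameter $7^j$. It has at most $2(7m)^j$ vertices and a symmetry exchanging the terminals. Each copy of $H_j$ is isometrically embedded in $H_{j+1}$.

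Let $Z$ be a finite metric space of diameter at most $1$, with a base point $z$. Let $Y_j$ be the $\ell_1$ product $H_j\times Z$, with terminals $(s,z)$ and $(t,z)$.

\begin{lemma}\label{lem:recursion}
There is a universal integer $q\ge2$ such that the following holds for every integer $h\ge48$ and $m=q^h$. Put $\delta:=2\cdot7^j$. If $Y_j$ has a $(V,W)$-sequence from one terminal to the other, then $Y_{j+1}$ has a $(V',7W)$-sequence from one terminal to the other, where
\[
V'=7V+\tfrac1{16}\max\bigl\{h\delta,\sqrt{h\delta V}\bigr\}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We add the factors one at a time. Suppose the product of the previous factors has a cyclic sequence with $V/W=r$. For any $\sigma>0$, we can scale that product down and repeat its sequence many times, obtaining a space $Z$ of diameter at most $1$ with a cyclic $(r\sigma,\sigma)$-sequence. For the first factor, let $Z$ be a point and $r=\sigma=0$.

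Running this sequence in $\{s\}\times Z$ and then requesting $(t,z)$ gives an $(r\sigma,1+\sigma)$-sequence in $Y_0$. Applying Lemma~\ref{lem:recursion} repeatedly gives a $(7^jx_j,7^j(1+\sigma))$-sequence in $Y_j$, where
\[
x_0=r\sigma,\qquad x_{j+1}\ge x_j+\tfrac1{112}\max\bigl\{h,\sqrt{hx_j}\bigr\}.
\]
Hence $\sqrt{x_{j+1}}\ge\sqrt{x_j}+\sqrt h/336$. After $D$ steps, set $\kappa:=D\sqrt h/336$ and choose $\sigma:=r/\kappa^2$. The resulting ratio is at least
\[
\frac{(\sqrt{r\sigma}+\kappa)^2}{1+\sigma}=r+\kappa^2 .
\]
Appending an independent mirror image makes the sequence cyclic with the same ratio. The new factor $H_D$ therefore adds $\Omega(hD^2)$ to the lower bound.

It remains to choose the parameters for the $i$th factor. Let $D$ be the largest integer with $2(7q^{48})^D\le\Delta_i$; we have $D\ge1$ if $\Delta_0$ is large enough. Let $h\ge48$ be the largest integer with $2(7q^h)^D\le n_i$. Then $H_D$ has at most $n_i$ points and aspect ratio $7^D\le\Delta_i$, and later rescalings preserve both facts. Moreover $D=\Omega(\log\Delta_i)$ and $hD=\Omega(\log n_i)$.
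\end{proof}

\subsection{Splitting a sequence into chunks}\label{sec:chunks}

Fix a $(V,W)$-sequence in a space $Y$ of diameter at most $\delta$. Put $R_0:=\{s\}$, and let $\cF_i$ be the $\sigma$-field generated by $R_0,\ldots,R_i$.

\begin{lemma}\label{lem:value}
There are $\cF_i$-measurable $1$-Lipschitz functions $f_i:Y\to[-\delta,\delta]$ and $\cF_i$-measurable numbers $a_i\in[0,\delta]$ such that $\E\sum_{i<\tau}a_i\ge V$ and
\[
\E[f_{i+1}(y)\mid\cF_i]=f_i(y)+a_i\qquad\text{for all }i<\tau\text{ and }y\in R_i .
\]
\end{lemma}

\begin{proof}
Define the optimal remaining cost by $U_{\tau+1}:=0$ and
\[
U_i(y):=\min_{y'\in R_i}\bigl\{d(y,y')+\E[U_{i+1}(y')\mid\cF_i]\bigr\}.
\]
Each $U_i$ is $1$-Lipschitz, so $U_i(y)=\E[U_{i+1}(y)\mid\cF_i]$ for $y\in R_i$. Let $y_0:=s$, and let $y_{i+1}$ attain the minimum defining $U_{i+1}(y_i)$. This is an online strategy, and
\[
U_{i+1}(y_i)=d(y_i,y_{i+1})+U_{i+1}(y_{i+1}).
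\]
The choices $a_i:=\E[d(y_i,y_{i+1})\mid\cF_i]$ and $f_i:=U_i-U_i(y_i)$ now have the stated properties.
\end{proof}

We issue the sequence in \emph{chunks}. A chunk begins with a \emph{budget} $b=\delta$ and repeats the following \emph{attempt} while $b>0$ and requests remain. Let $R_i$ be the current request and put $p:=\min\{1,b/a_i\}$, with $p=1$ if $a_i=0$. Issue $R_{i+1}$ with probability $p$. Whether or not it is issued, subtract $pa_i$ from $b$.

Let $f$ denote the function $f_i$ of the current request. By Lemma~\ref{lem:value},
\begin{equation}\label{eq:attempt}
\text{an attempt preserves $f(y)+b$ in expectation, for each $y$ in the current request.}
\end{equation}
Since $a_i\le\delta$, every chunk issues at least one request, so the number $N$ of chunks satisfies $1\le N\le\tau$. The budget spent on an attempt is the conditional expectation of $a_i\cdot\one\{R_{i+1}\text{ is issued}\}$. The expected total spending is thus $\E\sum_{i<\tau}a_i$, and
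\begin{equation}\label{eq:chunks}
\delta\cdot\E N\ge V .
\end{equation}

\subsection{The slowest branch}

\begin{lemma}\label{lem:max}
There is a universal integer $q\ge2$ with the following property. Let $h\ge1$ be an integer and $m=q^h$. Let $N_1,\ldots,N_m$ be i.i.d.\ bounded positive integers with mean $\nu$. Let $J_\beta$ be the number of fair coin flips needed to see $N_\beta$ heads, using independent coins for each $\beta$. Then
\[
\E\max_\beta J_\beta\ge2\nu+\tfrac14\max\bigl\{h,\sqrt{h\nu}\bigr\}.
\]
\end{lemma}

\begin{proof}
Let $S_\beta(j)+2j$ be the time of the $j$th head for index $\beta$. Then $S_\beta$ is a mean-zero random walk, and $J_\beta=2N_\beta+S_\beta(N_\beta)$.

Suppose that, for some $j\ge1$ and $g>0$, the event $\{N_\beta\ge j,\ S_\beta(j)\ge g\}$ has probability at least $1/(m-1)$. Conditioned on this event, $J_\beta$ has mean at least $2\nu+g$. Select the first $\beta\ge2$ for which the event occurs, or $\beta=1$ if there is none. The former case has probability at least $1/2$, and so
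\begin{equation}\label{eq:gain}
\E\max_\beta J_\beta\ge2\nu+g/2 .
\end{equation}
For $j=1$ and $g=h$, the event has probability $2^{-h-1}$, which suffices for large $q$. This gives a gain of $h/2$, and proves the lemma when $\nu<2h$.

Assume now that $\nu\ge2h$. If $\Pr[N_1<\nu/2]\ge1/2$, then Jensen's inequality gives
\[
\E\max\{J_1,J_2\}\ge2\,\E\max\{N_1,\nu\}=2\nu+2\,\E(\nu-N_1)_+\ge2\nu+\nu/2,
\]
which is enough.

Otherwise, put $K:=\lfloor\nu/(2h)\rfloor\ge\nu/(4h)$. Take $j:=hK\le\nu/2$ and $g:=h\sqrt K\ge\sqrt{h\nu}/2$. By the central limit theorem, $p_0:=\inf_{i\ge1}\Pr[S_1(i)\ge\sqrt i\,]$ is positive. Splitting the first $j$ steps into $h$ blocks of length $K$ shows that the event has probability at least $p_0^h/2$. So \eqref{eq:gain} applies when $q$ is large.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:recursion}]
Each branch of $Y_{j+1}$ consists of seven copies of $Y_j$, and $\diam Y_j\le\delta$. The new sequence has three stages, and every run of the given sequence uses fresh randomness.

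\emph{Stage 1.} Run the given sequence in the first, second, and third copies in turn. Each request is the union, over all branches, of the same set. The map that identifies all branches is $1$-Lipschitz, so every online strategy pays at least $3V$ in expectation.

\emph{Stage 2.} Each branch runs an independent realization of the sequence in its fourth copy, split into chunks as in Section~\ref{sec:chunks}. The stage proceeds in rounds. At the start of a round, each remaining branch independently receives a budget of $\delta$ with probability $1/2$. The corresponding chunks are then run one after another. Whenever a branch issues a request, we request the union of the current requests of all remaining branches.

When a branch has issued its last request and other branches remain, we remove it and request the union for the others. The stage ends when the only remaining branch, the \emph{survivor}, issues its last request. The number of requests is bounded. The number of rounds is $J=\max_\beta J_\beta$, in the notation of Lemma~\ref{lem:max}, with $N_\beta$ the number of chunks of branch $\beta$.

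\emph{Stage 3.} Run the given sequence in the last three copies of the survivor. Every online strategy pays at least $3V$ in expectation.

An offline strategy can follow the survivor from the beginning, at cost at most $7W$. It remains to bound the online cost of Stage~2. We may let the strategy see all coin flips as they occur.

For $y$ in the fourth copy of branch $\beta$, define $\Psi(y):=f^\beta(y)+b^\beta$, where $f^\beta$ and $b^\beta$ are the current function and budget of that branch. The values of $\Psi$ lie in $[-\delta,2\delta]$. The fourth copies of different branches are at distance at least $6\cdot7^j=3\delta$. So $\Psi$ is always $1$-Lipschitz on the union of the fourth copies.

Let $y$ be the position of the strategy, which lies in the current request of a remaining branch. Consider the cost paid so far in this stage plus $\Psi(y)$.
\begin{itemize}
\item At the start of a round, all remaining branches have budget $0$, so the new budgets increase this quantity by $\delta/2$ in expectation.
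\item An attempt in any branch leaves $\Psi(y)$ unchanged in expectation, by \eqref{eq:attempt} and the independence of the branches.
\item A move of the strategy cannot decrease the quantity, as $\Psi$ is $1$-Lipschitz.
\end{itemize}
The increments are bounded, each round has a bounded number of steps, and $\E J<\infty$. Optional stopping shows that the expected cost of Stage~2 is at least $\frac\delta2\E J-3\delta$. By Lemma~\ref{lem:max} and \eqref{eq:chunks}, this is at least
\[
V+\tfrac18\max\bigl\{h\delta,\sqrt{h\delta V}\bigr\}-3\delta\ \ge\ V+\tfrac1{16}\max\bigl\{h\delta,\sqrt{h\delta V}\bigr\},
\]
where we used $h\ge48$. Adding the costs of the three stages gives $V'$.
\end{proof}

\begin{thebibliography}{BCLL19}

\bibitem[ABBS10]{ABBS10}
J.~Abernethy, P.~L. Bartlett, N.~Buchbinder, and I.~Stanton.
A regularization approach to metrical task systems. In \emph{ALT}, 2010.

\bibitem[ALST14]{ALST14}
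J.~Abernethy, C.~Lee, A.~Sinha, and A.~Tewari.
Online linear optimization via smoothing. In \emph{COLT}, 2014.

\bibitem[BCLL19]{BCLL19}
S.~Bubeck, M.~B. Cohen, J.~R. Lee, and Y.~T. Lee.
Metrical task systems on trees via mirror descent and unfair gluing. In \emph{SODA}, 2019.

\bibitem[BCR23]{BCR23}
S.~Bubeck, C.~Coester, and Y.~Rabani.
The randomized $k$-server conjecture is false! In \emph{STOC}, 2023.

\bibitem[BLS92]{BLS92}
A.~Borodin, N.~Linial, and M.~E. Saks.
An optimal on-line algorithm for metrical task system. \emph{J. ACM}, 39(4), 1992.

\bibitem[BM04]{BM04}
Y.~Bartal and M.~Mendel.
Multi-embedding of metric spaces. arXiv:cs/0408003, 2004.

\bibitem[CL19]{CL19}
C.~Coester and J.~R. Lee.
Pure entropic regularization for metrical task systems. In \emph{COLT}, 2019.

\bibitem[EL21]{EL21}
F.~Ebrahimnejad and J.~R. Lee.
Multiscale entropic regularization for MTS on general metric spaces. arXiv:2111.10908, 2021.

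\bibitem[FRT04]{FRT04}
J.~Fakcharoenphol, S.~Rao, and K.~Talwar.
A tight bound on approximating arbitrary metrics by tree metrics. \emph{J. Comput. Syst. Sci.}, 69(3), 2004.

\bibitem[Han57]{Han57}
J.~Hannan.
Approximation to Bayes risk in repeated play. In \emph{Contributions to the Theory of Games III}, 1957.

\bibitem[Hwa26]{Hwa26}
J.~Hwang.
Tight bounds for randomized generalized $k$-server on uniform metrics. arXiv:2610.37192, 2026.

\bibitem[KT04]{KT04}
E.~Koutsoupias and D.~S. Taylor.
The CNN problem and other $k$-server variants. \emph{Theoret. Comput. Sci.}, 324, 2004.

\bibitem[KV05]{KV05}
A.~Kalai and S.~Vempala.
Efficient algorithms for online decision problems. \emph{J. Comput. Syst. Sci.}, 71(3), 2005.

\bibitem[MPX13]{MPX13}
G.~L. Miller, R.~Peng, and S.~C. Xu.
Parallel graph decompositions using random shifts. In \emph{SPAA}, 2013.

\end{thebibliography}

\end{document}
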